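\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ddc}{\sqrt{-1}\partial\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Fcal}{\mathcal F}
\numberwithin{equation}{section}

\begin{document}

\title{Interior regularity for generalised complex Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an interior estimate of Pogorelov type for the complex Monge--Amp\`ere equation, the complex $k$-Hessian equations, and all generalised complex Hessian equations defined by right-Noetherian polynomials on K\"ahler manifolds. A H\"older continuous solution, with any exponent, is smooth wherever it lies strictly below an admissible function that it dominates on the boundary. This determines the singular set exactly, and gives interior smoothness for the Dirichlet problem with zero boundary values on every bounded Lipschitz pseudoconvex domain. The main ingredient is a maximum principle on the singular set. Finally, we use a partial Legendre transform to construct explicit singular solutions in $\CC^2$. They show that the theorem fails for the modulus of continuity $\exp(-|\log r|^\theta)$ for every $\theta<1$, that interior regularity fails on hyperconvex domains, and that the Laplacian of a H\"older solution need not be controlled by any power weight.
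\end{abstract}

\tableofcontents

\section{Introduction}

Interior second-order estimates are the basic tool for studying a fully nonlinear equation with rough boundary data. For the real Monge--Amp\`ere equation, Pogorelov \cite{Po} bounded the Hessian of a solution inside every relatively compact section, and Caffarelli \cite{Ca} described the sets on which strict convexity can fail. Chou and Wang \cite{CW} extended Pogorelov's estimate to the real $k$-Hessian equations. The complex counterpart is a long-standing problem, already for the Monge--Amp\`ere equation. An estimate was proposed by Schulz \cite{Sc}, but its proof has a gap (see \cite{B00}). Singular solutions exist (\cite{B99}, \cite{He}), and interior smoothness has been obtained under additional hypotheses. These include smooth boundary data with a smooth subsolution (\cite{CKNS}, \cite{Gu}), convexity of the domain \cite{B00}, a $W^{2,p}$ bound with $p$ large (\cite{BD}, \cite{DK14}), and a $C^{1,\beta}$ bound with $\beta$ close to $1$ \cite{LLZ}. On compact manifolds, the recent works \cite{GM} and \cite{FLZZ2} prove smoothness outside an analytic set, in situations where there is a barrier with poles along that set.

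In this paper, we prove the interior estimate for the class of operators whose geodesics were studied by Ghosh, Jin, Wang and Xu \cite{GJWX}. Their Hessian estimates are global and use smooth endpoints as barriers. Here the boundary values and the barrier are only continuous, and the domain is arbitrary.

Let $(X,\omega)$ be a connected K\"ahler manifold of dimension $n$, not necessarily compact. Let $\chi$ be a smooth closed real $(1,1)$-form, and write $\chi_u=\chi+\ddc u$. Consider
\[
 f(x)=\sum_{k=0}^dc_k\binom nkx^k,\qquad g(A)=\sum_{k=0}^dc_k\sigma_k(A),\qquad c_d>0,\quad 2\le d\le n.
\]
We assume that $f$ is right-Noetherian, that is, the largest real roots of $f,f',\dots,f^{(d-1)}$ exist and form a nonincreasing sequence. Let $\Upsilon$ be the component of $\{g>0\}$, in the space of Hermitian matrices, that contains the large multiples of the identity. We identify $(1,1)$-forms with their matrices in $\omega$-unitary frames, and put
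\[
 \mathcal H=\{\varphi\in C^\infty(X,\RR):\chi_\varphi\in\Upsilon\}.
\]
For a fixed $h\in C^\infty(X,\RR)$, we study the equation
\begin{equation}\label{eq:main}
 g(\chi_u)=e^h,\qquad \chi_u\in\Upsilon .
\end{equation}
The choice $g=\sigma_k$ gives the complex $k$-Hessian equation, and $k=n$ gives the Monge--Amp\`ere equation. The $J$-equation and the Hessian quotient equations with constant coefficients take the form \eqref{eq:main} after a small constant is added to their polynomials (see \cite[Section 2.1]{FLZZ1}). Solutions and admissible functions are understood in the viscosity sense (Definition \ref{def:visc}). Our main theorem is as follows.

\begin{thm}\label{thm:main}
Assume $\mathcal H\neq\emptyset$. Let $\Omega$ be an open set contained in a compact set $\mathcal K\subset X$, and let $0<\gamma\le1$. Suppose that $u\in C(\overline\Omega)\cap C^\gamma_{\rm loc}(\Omega)$ solves \eqref{eq:main} in $\Omega$, and that $v\in C(\overline\Omega)$ is admissible in $\Omega$ with $v\le u$ on $\partial\Omega$.
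\begin{enumerate}
\item The function $u$ is smooth in $\{u<v\}$.
\item If the $C^\gamma(\overline\Omega)$ norms of $u$ and $v$ are at most $M$, then for all $\tau>0$ and $\ell\ge1$,
\[
 |\nabla^\ell u|\le C\quad\text{on }\{u\le v-\tau\}.
\]
Here $C$ depends only on $\tau,\ell,\gamma,M$ and the fixed data $\mathcal K,\omega,\chi,g,h$.
\end{enumerate}
\end{thm}

The assumption $\mathcal H\ne\emptyset$ is automatic for $X=\CC^n$ with the flat metric and $\chi=0$. Taking there $g=\sigma_k$ and $v=0$ gives the setting of Pogorelov's estimate. The constant in (2) comes from a compactness argument and is not explicit.

The \emph{singular set} $S$ of a solution is the complement of the largest open set on which it is smooth. We deduce Theorem \ref{thm:main} from a local statement about $S$.

\begin{thm}\label{thm:max}
Let $u$ be a locally H\"older continuous solution of \eqref{eq:main} in an open subset of $X$, and let $x_0\in S$. If $v$ is continuous and strictly admissible near $x_0$, then the restriction of $v-u$ to $S$ does not have a local maximum at $x_0$.
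\end{thm}

The difficulty lies in the third-order terms. In the real case they leave a surplus, which absorbs the derivatives of the weight $(v-u)^\beta$. In the complex case there is no surplus. We proceed in three steps instead.
\begin{enumerate}
\item We construct smooth solutions $\varphi_\delta$ with $|\varphi_\delta-u|\le\delta$ and Laplacian at most $\delta^{-N}$. The exponent $N$ is finite because $u$ is H\"older continuous.
\item Given a bound $W$ for the Laplacian, we use an exponential weight whose coefficient is of order $\log W$. Near a strict maximum of $(v-u)|_S$, this improves $W$ to $W^{1-\kappa}$ for a fixed $\kappa>0$. After finitely many repetitions the exponent $N$ is as small as we wish.
\item A pointwise comparison of two nearby solutions turns a small exponent into a uniform bound.
\end{enumerate}
Several ingredients are borrowed. The test function goes back to Hou--Ma--Wu \cite{HMW} and Sz\'ekelyhidi \cite{Sz}, and the penalized equation is modelled on \cite{Be} and \cite{LN}. Interpolation is used for the gradient estimate in \cite{ZZ}. Savin's theorem \cite{Sa} is combined with compactness to propagate regularity in \cite{SY}. The third step plays the role of the theorem of \cite{LLZ} for our class of equations.

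Theorem \ref{thm:main} determines the singular set. Let $\widehat u$ be the supremum of all $v\in C(\overline\Omega)$ that are admissible in $\Omega$ and satisfy $v\le u$ on $\partial\Omega$.

\begin{cor}\label{cor:sing}
In the setting of Theorem \ref{thm:main}, $S=\{x\in\Omega:u(x)=\widehat u(x)\}$. Moreover, no smooth strictly plurisubharmonic function attains a local maximum on $S$. In particular, $S$ has no isolated points.
\end{cor}

For example, a H\"older continuous $\epsilon$-geodesic in the sense of Chen \cite{Ch} is singular exactly where it touches the weak geodesic with the same endpoints. We also obtain the following existence theorem.

\begin{cor}\label{cor:dir}
Let $\Omega\subset\CC^n$ be a bounded pseudoconvex domain with Lipschitz boundary, $2\le k\le n$, and $h\in C^\infty(\overline\Omega)$. Then the problem
\[
 \sigma_k(u_{i\bar j})=e^h\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega
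\]
has a $k$-subharmonic solution in $C^\infty(\Omega)\cap C^\gamma(\overline\Omega)$ for some $\gamma>0$.
\end{cor}

Finally, we show that both the hypothesis and the form of Theorem \ref{thm:main} are forced. On every bounded hyperconvex domain, the problem
\begin{equation}\label{eq:MA}
 \det(u_{i\bar j})=1\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega
\end{equation}
has a unique continuous plurisubharmonic solution \cite{B96}. It is smooth if $\Omega$ is convex \cite{B00}.

\begin{thm}\label{thm:ex}
The following statements hold in $\CC^2$.
\begin{enumerate}
\item For every $0<\theta<1$, there is a bounded hyperconvex domain $\Omega$ on which the solution of \eqref{eq:MA} has modulus of continuity $C\exp(-|\log r|^\theta)$ and does not belong to $C^2(\Omega)$. The estimate in Theorem \ref{thm:main}(2) fails, even for smooth solutions, if the H\"older bound is replaced by this modulus.
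\item For every $0<\gamma<1$, there is a bounded hyperconvex domain $\Omega$ on which the solution of \eqref{eq:MA} belongs to $C^\gamma(\overline\Omega)\cap C^\infty(\Omega)$, while $(-u)^\beta\Delta u$ is unbounded for every $\beta>0$.
\end{enumerate}
\end{thm}

Thus there is no interior estimate depending only on $\sup|u|$, and the constant in Theorem \ref{thm:main}(2) cannot be a power of $\tau$. The examples come from the partial Legendre transform, which is also the main tool of \cite{GJWX}. In our situation it is the Gibbons--Hawking ansatz \cite{GH} with a continuous distribution of centres. Such distributions appear in a different context in \cite{Hat}.

The paper is organized as follows. Section 2 contains the algebraic facts and the regularity theorems that we use. Section 3 proves a Hessian estimate with explicit dependence on a large parameter. In Section 4, we construct the approximations $\varphi_\delta$, and in Section 5, we estimate them near the singular set. Theorems \ref{thm:main} and \ref{thm:max} are proved in Section 6, the two corollaries in Section 7, and Theorem \ref{thm:ex} in Section 8.

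\noindent{\bf Tool and computational resource disclosure:} The arguments and the text were produced by an AI language model. No proof depends on a computer calculation.

\section{Preliminaries}

Replacing $\chi$ by $\chi+c\omega$ and $g(A)$ by $g(A-cI)$ does not change \eqref{eq:main}. We may therefore assume that $c_{d-1}=0$. Let $\Gamma_d=\{\sigma_1>0,\dots,\sigma_d>0\}$. The following facts are due to Lin \cite{Lin} and Fang--Ma \cite{FM}. They are collected in \cite[Section 2]{GJWX} and \cite[Section 2.1]{FLZZ2}.

\begin{lem}\label{lem:cone}
The set $\Upsilon$ is convex and stable under addition of semipositive matrices, and $g=0$ on $\partial\Upsilon$. On $\Upsilon$, the function $F=\log g$ is concave, and every partial derivative of $g$ in the eigenvalues that is not identically zero is positive. Finally, $\Upsilon\subset\Gamma_d$. In particular, $|A|<\tr A$ for $A\in\Upsilon$.
\end{lem}

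Taylor expansion in the direction of the identity then gives
\begin{equation}\label{eq:gap}
 g(A+\epsilon I)\ge c_d\binom nd\epsilon^d\qquad(A\in\overline\Upsilon,\ \epsilon>0).
\end{equation}
Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $A\in\Upsilon$. Write $F_i=\partial F/\partial\lambda_i$ and $\Fcal=\sum_iF_i$. Symmetry and concavity give $F_1\le\dots\le F_n$.

\begin{lem}\label{lem:ell}
On $\Upsilon$, we have $F_1\ge1/\tr A$ and $\Fcal\le C(1+\tr A)^{d-1}/g(A)$.
\end{lem}
\begin{proof}
Since $g$ is affine in each eigenvalue, $g(\lambda-te_1)=g(\lambda)(1-tF_1)$. Hence $\lambda-te_1$ stays in $\Upsilon$, and has positive trace, for $0\le t<1/F_1$. This is the first bound. The second follows from $|A|<\tr A$.
\end{proof}

The next lemma is a quantitative form of strict concavity.

\begin{lem}\label{lem:trace}
Let $A,B\in\Upsilon$ with $g(A)=g(B)$, and put $s=DF(A)(B-A)$. Then $s\ge0$ and
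\[
 \tr A-\tr B\le C_d\,s^{1/d}\tr A .
\]
\end{lem}
\begin{proof}
The polynomial $P(t)=g(A+t(B-A))/g(A)$ has degree at most $d$. Concavity of $F$ gives $1\le P(t)\le e^{st}$ on $[0,1]$, so $s\ge0$. If $s\le1$, then $|P-1|\le2s$ on $[0,1]$. Bounding the coefficients of $P-1$, we get $|P(t)-1|\le C's\,t^d$ for $t\ge1$, with $C'\ge1$ depending only on $d$. If $s=0$, the ray $A+t(B-A)$, $t\ge0$, stays in $\Upsilon$, so $\tr B\ge\tr A$. Otherwise put $t_*=(2C's)^{-1/d}$. We claim that $\tr A-\tr B\le\tr A/t_*$. If $t_*\le1$, this follows from $\tr B>0$. If $t_*>1$, then $P\ge1/2$ on $[0,t_*]$, so $A+t_*(B-A)$ lies in $\Upsilon$ and has positive trace.
\end{proof}

Let $\bar g=g$ on $\Upsilon$ and $\bar g=0$ outside $\Upsilon$. This function is continuous and nondecreasing.

\begin{defn}\label{def:visc}
An upper semicontinuous function $u$ is a \emph{subsolution} of \eqref{eq:main} if $\bar g(\chi_\phi)\ge e^h$ at every point where a $C^2$ function $\phi$ touches $u$ from above. A continuous subsolution is a \emph{solution} if also $\bar g(\chi_\phi)\le e^h$ wherever $\phi$ touches $u$ from below. A continuous function $v$ is \emph{admissible} if $\chi_\phi\in\overline\Upsilon$ wherever $\phi$ touches $v$ from above. It is \emph{strictly admissible} if, locally, this holds with $\chi_\phi-\epsilon\omega$ in place of $\chi_\phi$ for some $\epsilon>0$.
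\end{defn}

Solutions and admissible functions are stable under locally uniform limits \cite{CIL}. For $g=\sigma_k$ in $\CC^n$, these notions agree with those of pluripotential theory (\cite{EGZ}, \cite{Lu}). For a smooth function $\varphi$ with $\chi_\varphi\in\Upsilon$, we write
\[
 w_\varphi=\tr_\omega\chi_\varphi,\qquad \Lcal=F^{i\bar j}(\chi_\varphi)\partial_i\partial_{\bar j}.
\]
We use two known regularity theorems.

\begin{lem}\label{lem:reg}
\begin{enumerate}
\item Suppose that $\varphi$ is smooth, $\chi_\varphi\in\Upsilon$ and $g(\chi_\varphi)=e^{\tilde h}$. Bounds for $|\varphi|$, $w_\varphi$ and $\|\tilde h\|_{C^1}$ give an interior $C^{2,\alpha}$ bound for $\varphi$, for some $\alpha>0$.
\item Let $u$ be a smooth solution of \eqref{eq:main} near a compact set $E$. All solutions that are sufficiently close to $u$ in the supremum norm on a fixed neighbourhood of $E$ are smooth near $E$, with uniform bounds for each derivative.
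\end{enumerate}
\end{lem}
\begin{proof}
In (1), $\chi_\varphi$ lies in a compact subset of $\Upsilon$, and the complex Evans--Krylov estimate \cite{TWWY} applies. For (2), consider in a chart the operator $(D^2\phi,x)\mapsto\bar g(\chi_u+\ddc\phi)-e^h$. It is degenerate elliptic and vanishes at $D^2\phi=0$. Near $D^2\phi=0$, it is smooth and uniformly elliptic. By Savin's theorem \cite[Theorem 1.1]{Sa}, its viscosity solutions with sufficiently small supremum norm have small interior $C^{2,\alpha}$ norm. Schauder estimates give the higher derivatives.
\end{proof}

\section{Hessian estimate with a large parameter}

The point of the following estimate is that it depends polynomially on $A$.

\begin{prop}\label{prop:hess}
Let $D\Subset X$ be open, let $v$ be smooth near $\overline D$ with $\chi_v\in\Upsilon$, and let $m>0$. There are constants $A_0\ge1$ and $C$, depending only on $D,\omega,\chi,g,v,m$, with the following property. Suppose that $\varphi$ is smooth on $D$ and
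\begin{equation}\label{eq:gen}
 \chi_\varphi\in\Upsilon,\qquad \log g(\chi_\varphi)=\tilde h:=h_0+b\varphi,
\end{equation}
where $h_0$ and $b\ge0$ are smooth. Suppose that $|v-\varphi|\le2m$, and that $K\ge1$ satisfies
\begin{equation}\label{eq:K}
 \sup_D|\partial\varphi|^2\le K,\qquad \|h_0\|_{C^2}+(1+\|\varphi\|_\infty)\|b\|_{C^2}\le\sqrt K .
\end{equation}
Let $\lambda_1$ be the largest eigenvalue of $\chi_\varphi$. For $A\ge A_0$, put
\[
 \begin{gathered}
 \Phi=\log\lambda_1+H(|\partial\varphi|^2)+\xi(v-\varphi),\\
 H(t)=-\frac12\log\Big(2-\frac tK\Big),\qquad \xi(t)=A\Big(t+\frac{t^2}{8m}\Big).
 \end{gathered}
\]
Then $\lambda_1\le CA^{3/2}K(1+\tilde h_+)$ at every local maximum of $\Phi$, where $\tilde h_+=\max(\tilde h,0)$.
\end{prop}

\begin{proof}
Write $P=|\partial\varphi|^2$ and $y=v-\varphi$. On the relevant intervals,
\[
 \frac1{4K}\le H'\le\frac1{2K},\qquad H''=2(H')^2,\qquad \frac A2\le\xi'\le\frac{3A}2,\qquad \xi''=\frac A{4m}.
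\]
Take normal coordinates at the maximum point in which $\chi_\varphi=(\mathfrak g_{i\bar j})$ is diagonal with decreasing entries. The smooth function $Q=\mathfrak g_{1\bar1}/\omega_{1\bar1}$ is at most $\lambda_1$, with equality at this point. We may thus replace $\lambda_1$ by $Q$ in $\Phi$. We may also assume $\lambda_1\ge K+|\chi|$. Put $\Sigma=\sum_iF_i\lambda_i^2$ and $q_i=Q_i/\lambda_1$.

Differentiate \eqref{eq:gen} twice in the first direction. We use the formula for the second derivative of a concave spectral function (see \cite[(67)]{Sz}), and the identity $\nabla_1\mathfrak g_{i\bar1}=\nabla_i\mathfrak g_{1\bar1}$, which holds because $\chi_\varphi$ is closed. This gives
\[
 \Lcal Q\ge\tilde h_{1\bar1}+\sum_{\lambda_i<\lambda_1}\frac{F_i-F_1}{\lambda_1-\lambda_i}|Q_i|^2-C\lambda_1\Fcal .
\]
Since $b\varphi_{1\bar1}\ge0$, \eqref{eq:K} gives $\tilde h_{1\bar1}\ge-CK\ge-C\lambda_1$. Hence
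\begin{equation}\label{eq:LQ}
 \Lcal\log Q\ge-\sum_ie_i|q_i|^2-C\Fcal-C,
\end{equation}
where $e_i=F_i$ if $\lambda_i>\lambda_1/2$, and otherwise $e_i$ is the positive part of
\[
 F_i-\lambda_1\frac{F_i-F_1}{\lambda_1-\lambda_i}=\frac{\lambda_1F_1-\lambda_iF_i}{\lambda_1-\lambda_i}.
\]
In both cases $e_i\le F_i$, and for every $\tau>0$,
\begin{equation}\label{eq:ei}
 e_i\le2F_1+2F_i\frac{|\lambda_i|}{\lambda_1}\le\tau F_i+\Big(2+\frac1\tau\Big)\frac{\Sigma}{\lambda_1^2}.
\end{equation}

Differentiating \eqref{eq:gen} once gives
\[
 \Lcal P\ge\tfrac12\Sigma-CK\Fcal+2\Real\langle\partial\tilde h,\partial\varphi\rangle .
\]
The last term is at least $-CK$, by \eqref{eq:K} and $bP\ge0$. Therefore
\begin{equation}\label{eq:LH}
 \Lcal H(P)\ge\frac\Sigma{8K}+H''\sum_iF_i|P_i|^2-C\Fcal-C.
\end{equation}
Fix $\epsilon>0$ with $\chi_v-\epsilon\omega\in\Upsilon$ on $\overline D$. Concavity of $F$ gives $\Lcal y\ge\epsilon\Fcal+F(\chi_v-\epsilon\omega)-\tilde h$, so
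\begin{equation}\label{eq:Lxi}
 \Lcal\xi(y)\ge\frac{A\epsilon}2\Fcal-CA(1+\tilde h_+)+\xi''\sum_iF_i|y_i|^2.
\end{equation}

At the maximum point, $q_i=-H'P_i-\xi'y_i$. We apply \eqref{eq:ei} with $\tau=\xi''/(2(\xi')^2)$, for which $1/\tau\le18mA$. Since $|\partial y|^2\le CK$, we obtain
\begin{align*}
 \sum_ie_i|q_i|^2&\le2(H')^2\sum_iF_i|P_i|^2+2(\xi')^2\sum_ie_i|y_i|^2\\
 &\le H''\sum_iF_i|P_i|^2+\xi''\sum_iF_i|y_i|^2+CA^3K\frac\Sigma{\lambda_1^2}.
\end{align*}
Add \eqref{eq:LQ}, \eqref{eq:LH} and \eqref{eq:Lxi}, and choose $A_0$ so that the coefficient of $\Fcal$ is nonnegative. Then
\[
 0\ge\Lcal\Phi\ge\Sigma\Big(\frac1{8K}-\frac{CA^3K}{\lambda_1^2}\Big)-CA(1+\tilde h_+).
\]
Thus either $\lambda_1\le CA^{3/2}K$ or $\Sigma\le CAK(1+\tilde h_+)$. By Lemma \ref{lem:ell}, $\Sigma\ge F_1\lambda_1^2\ge\lambda_1/n$, which finishes the proof.
\end{proof}

\section{Existence of $\delta$-approximations}

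To avoid boundary estimates, we construct the approximations on a closed manifold.

\subsection{Reduction to a torus}

Let $u$ be a continuous subsolution near $x_0$. In suitable coordinates centred at $x_0$, we have $\omega=\ddc(|z|^2+O(|z|^3))$. Cut off the error term at a small scale, and then rescale the coordinates. Writing $B_j=\{|z|<j\}$, we obtain a K\"ahler metric on $\CC^n$ that equals $\omega$ on $B_7$ and is flat outside a ball. It descends to a torus $T$ with a sufficiently large lattice. We keep the name $\omega$ for it, and extend $h|_{B_7}$ smoothly to $T$.

Write $\chi=\ddc\rho_0$ on $B_7$, and put
\[
 \rho=\rho_0-\Lambda(|z|^2-25),\qquad \chi'=\Lambda\ddc|z|^2 .
\]
For large $\Lambda$, we have $\chi'\in\Upsilon$ and $g(\chi')\ge e^h$ on $T$. We also have $u+\rho>0$ on $\overline B_4$ and $u+\rho<0$ near $\partial B_6$. Let $u'=\max(u+\rho,0)$ on $B_6$ and $u'=0$ elsewhere. Then $u'$ is a subsolution on $T$ for the background form $\chi'$, and it is H\"older continuous if $u$ is. On $B_4$,
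\[
 u'=u+\rho,\qquad \chi'+\ddc u'=\chi_u .
\]
For statements on $B_4$, we may therefore assume that
\begin{equation}\label{eq:torus}
 X=T,\qquad \chi\in\Upsilon\text{ on }X,\qquad u\text{ is a subsolution on }X.
\end{equation}

\subsection{The penalized equation}

Assume \eqref{eq:torus}. Proposition \ref{prop:hess}, with $D=X$, $v=0$ and $A=A_0$, shows that every solution of \eqref{eq:gen} on $X$ satisfies
\begin{equation}\label{eq:global}
 \sup_Xw_\varphi\le CK(1+\sup_X\tilde h_+).
\end{equation}
Here $K$ is as in \eqref{eq:K}, and $C$ depends on $\varphi$ only through an upper bound for $\|\varphi\|_\infty$.

\begin{lem}\label{lem:exist}
If $b>0$ on $X$, then \eqref{eq:gen} has a smooth solution on $X$.
\end{lem}
\begin{proof}
Replace $h_0$ by $(1-s)\log g(\chi)+sh_0$, $0\le s\le1$. At $s=0$ the solution is $\varphi=0$. The linearization $\Lcal-b$ is invertible, and the maximum principle bounds $\|\varphi\|_\infty$. By \eqref{eq:global}, $\sup w_\varphi\le C(1+\sup|\partial\varphi|^2)$.

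For the gradient we use the blow-up argument of \cite{DK17}. Suppose that $M_j=\sup|\partial\varphi_j|=|\partial\varphi_j|(x_j)\to\infty$. The functions $\varphi_j(x_j+z/M_j)$ are bounded, with bounded gradient and bounded complex Hessian. A subsequence converges in $C^1_{\rm loc}(\CC^n)$ to a nonconstant bounded Lipschitz function. This limit is $d$-subharmonic, because $\Upsilon\subset\Gamma_d$. Its $d$-Hessian measure vanishes, because $e^{\tilde h}$ and the terms of $g$ of degree less than $d$ disappear under the rescaling. The Liouville theorem of \cite{DK17} states that such a function is constant, a contradiction. Lemma \ref{lem:reg}(1) and Schauder estimates now close the continuity method.
\end{proof}

\begin{lem}\label{lem:interp}
Let $U'\Subset U$ be open subsets of $X$ and $u\in C^\gamma(U)$. Suppose that $\varphi$ is smooth, with $|\varphi-u|\le\delta\le1$ and $0<w_\varphi\le W$ on $U$. If $W$ is large in terms of $U'$ and $U$, then
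\[
 |\partial\varphi|^2\le CW(\delta+W^{-\gamma/2})\quad\text{on }U',
\]
with $C$ independent of $\varphi,\delta,W$.
\end{lem}
\begin{proof}
The interior gradient estimate for the Laplacian on a ball of small radius $\rho$ gives $|\partial\varphi|\le C(\rho^{\gamma-1}+\delta\rho^{-1}+\rho W)$. Take $\rho^2=\sigma/W$, where $\sigma=\delta+W^{-\gamma/2}\le2$. Then $|\partial\varphi|^2\le CW(W^{-\gamma}\sigma^{-1}+\delta^2\sigma^{-1}+\sigma)\le CW\sigma$.
\end{proof}

\begin{prop}\label{prop:approx}
Assume \eqref{eq:torus}, and suppose that $u\in C^\gamma(X)$ is a solution on $B_4$. Put $N=14/\gamma$. For every sufficiently small $\delta>0$, there is a smooth solution $\varphi_\delta$ of \eqref{eq:main} on $B_1$ such that
\[
 |\varphi_\delta-u|\le\delta,\qquad w_{\varphi_\delta}\le\delta^{-N}.
\]
\end{prop}
\begin{proof}
Let $u_r$ be the mollification of $u$ at a small scale $r$, so that $|u_r-u|\le Cr^\gamma$ and $\|u_r\|_{C^2}\le Cr^{-2}$. Fix a smooth function $0\le\eta\le1$ with $\eta=0$ on $B_1$ and $\eta=1$ outside $B_2$. For $0<s\le1$, put $b=r^{-\gamma}(\eta+s(1-\eta))$. By Lemma \ref{lem:exist}, we can solve
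\begin{equation}\label{eq:pen}
 \log g(\chi_\varphi)=h+b(\varphi-u_r)\quad\text{on }X .
\end{equation}
All constants below are independent of $r$ and $s$. Write $\delta_r=r^\gamma\log(1/r)$.

\textbf{Step 1: the lower bound.} At a minimum point of $\varphi-u$, the subsolution property gives $g(\chi_\varphi)\ge e^h$, so $\varphi\ge u_r$ there. Hence $\varphi-u\ge-Cr^\gamma$ on $X$.

\textbf{Step 2: the upper bound.} Fix a smooth function $\zeta\ge0$, supported in $B_3$, with $\zeta=9-|z|^2$ on $B_2$. Put $\tilde u=u_r+C_1r^{-2}\zeta$, with $C_1$ so large that $\tr_\omega\chi_{\tilde u}<0$ on $\overline B_2$. At a maximum point of $\varphi-\tilde u$, we have $\chi_\varphi\le\chi_{\tilde u}$, so $\chi_{\tilde u}\in\Upsilon$. This point therefore lies outside $B_2$, and there
\[
 r^{-\gamma}(\varphi-\tilde u)\le b(\varphi-u_r)\le\log g(\chi_{\tilde u})-h\le C\log(1/r).
\]
It follows that $\varphi-u\le C\delta_r$ outside $B_3$.

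Next consider the maximum of $\varphi+\epsilon|z|^2-u$ over $\overline B_3$, for $\epsilon>0$. Suppose that it is attained at an interior point. Since $u$ is a solution,
\[
 g(\chi_\varphi)<g(\chi_\varphi+\epsilon\ddc|z|^2)\le e^h
\]
at that point, and so $\varphi<u_r$ there. Letting $\epsilon\to0$, we conclude that $|\varphi-u|\le C\delta_r$ on all of $X$.

\textbf{Step 3: the Hessian bound.} The right side of \eqref{eq:pen} is now bounded by $C\log(1/r)$ in absolute value. Condition \eqref{eq:K} holds with $K=Cr^{-6}+\sup|\partial\varphi|^2$. Let $W=\sup_Xw_\varphi$. If $W\ge r^{-7}$, then \eqref{eq:global} and Lemma \ref{lem:interp} give
\[
 1\le C\log(1/r)\big(r+\delta_r+r^{7\gamma/2}\big),
\]
which is false for small $r$. Thus $W\le r^{-7}$.

Fix $r$ and let $s\to0$. By Lemma \ref{lem:reg}(1) and Schauder estimates, a subsequence converges smoothly. The limit solves \eqref{eq:main} on $B_1$, where $\eta=0$. It remains to take $r=\delta^{2/\gamma}$.
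\end{proof}

The same equation regularizes barriers.

\begin{lem}\label{lem:smooth}
Let $v$ be continuous and strictly admissible near $x_0$. On some neighbourhood of $x_0$, it is a uniform limit of smooth functions $\varphi$ with $\chi_\varphi\in\Upsilon$.
\end{lem}
\begin{proof}
By \eqref{eq:gap}, $v$ is a subsolution near $x_0$ for a suitable constant function $h$. We may thus assume \eqref{eq:torus} with $v$ in place of $u$. Given $\epsilon>0$, choose a smooth $v'$ with $|v'-v|\le\epsilon$, and solve $\log g(\chi_\varphi)=h+\beta(\varphi-v')$ for a large constant $\beta$. As in Step 1 above, $\varphi\ge v-\epsilon$. At a maximum point of $\varphi-v'$, we have $g(\chi_\varphi)\le g(\chi_{v'})$. Hence $\varphi\le v'+C/\beta$, with $C$ independent of $\beta$.
\end{proof}

\section{Hessian estimate near the singular set}

In this section, $u$ and $\varphi_\delta$ are as in Proposition \ref{prop:approx}, and $x_0$ is the centre of $B_1$.

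\subsection{Lowering the exponent}

\begin{prop}\label{prop:lower}
Let $v$ be smooth near $x_0$, with $\chi_v\in\Upsilon$. Suppose that $v(x_0)=u(x_0)$, and that $v<u$ on $S\setminus\{x_0\}$ near $x_0$. Then for every $a>0$ there is a ball centred at $x_0$ on which $w_{\varphi_\delta}\le\delta^{-a}$ for all sufficiently small $\delta$.
\end{prop}
\begin{proof}
Put $\kappa=\frac12\min(1/N,\gamma/2)$. The statement holds for $a=N$. It suffices to show that if it holds for some $a\le N$ on a ball $B'$, then it holds for $(1-\kappa)a$ on a smaller ball.

Write $\varphi=\varphi_\delta$, $W=\delta^{-a}$ and $y=v-u$. Choose a concentric ball $B\Subset B'$ such that $v$ is smooth with $\chi_v\in\Upsilon$ near $\overline B$, and $y<0$ on $S\cap\overline B\setminus\{x_0\}$. Since $\delta\le W^{-1/N}$, Lemma \ref{lem:interp} gives
\[
 |\partial\varphi|^2\le K:=CW^{1-2\kappa}\quad\text{on }\overline B.
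\]
Choose $m>0$ such that $y<-m$ on the compact set $S\cap\partial B$. Put $\vartheta=\kappa/24$ and
\[
 D=B\cap\{-m<y<\vartheta m\}.
\]
This is a neighbourhood of $x_0$. Its boundary lies in $\{y=-m\}\cup E$, where
\[
 E=\big(\overline B\cap\{y=\vartheta m\}\big)\cup\big(\partial B\cap\{y\ge-m\}\big).
\]
The set $E$ is compact and disjoint from $S$. By Lemma \ref{lem:reg}(2), $w_\varphi\le C$ on $E$ for small $\delta$. The sets $D$ and $E$, and all constants $C$, are independent of $\delta$.

Take $\delta\le\vartheta m$, so that $-2m\le v-\varphi\le2\vartheta m$ on $\overline D$. Let $\Phi$ be the function of Proposition \ref{prop:hess}, with $h_0=h$, $b=0$ and
\[
 A=\frac2m\log W .
\]
The hypotheses of that proposition hold for small $\delta$. Note that $-\frac12\log2\le H\le0$. Moreover, $\xi$ is increasing on $[-2m,2m]$, and $|\xi(t)|\le6\vartheta\log W$ for $|t|\le2\vartheta m$. We estimate $\Phi$ at a maximum point in $\overline D$.
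\begin{itemize}
\item If $y=-m$ there, then $\xi(v-\varphi)\le\xi(-3m/4)\le-\log W$. Since $\lambda_1\le W$, we get $\Phi\le0$.
\item If the point lies in $E$, then $\Phi\le C+6\vartheta\log W$.
\item If the point lies in $D$, then Proposition \ref{prop:hess} gives $\Phi\le\log(CA^{3/2}K)+6\vartheta\log W$.
\end{itemize}
So the last bound holds on all of $\overline D$. Choose a ball $B''\subset B$, centred at $x_0$, on which $|y|<\vartheta m$. On $B''$ we have $\xi(v-\varphi)\ge-6\vartheta\log W$, and hence
\[
 w_\varphi\le n\lambda_1\le C(\log W)^{3/2}W^{1-2\kappa+12\vartheta}=C(\log W)^{3/2}W^{1-3\kappa/2}.
\]
This is at most $W^{1-\kappa}$ for small $\delta$.
\end{proof}

\subsection{Comparison of two solutions}

\begin{lem}\label{lem:compare}
Let $\varphi,\varphi'$ be smooth solutions of \eqref{eq:main} on $B_1$ with $|\varphi-\varphi'|\le\delta\le1$. Let $B\Subset B_1$ be a coordinate ball with centre $x$ and radius $\delta^{1/8}$. If $w_\varphi\le M$ on $B$, where $M\ge1$, then
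\[
 w_\varphi(x)\le\sup_Bw_{\varphi'}+CM^2\delta^{1/(4d)}.
\]
The constant $C$ depends only on $\omega,\chi,g,h$.
\end{lem}
\begin{proof}
Let $\Lcal$ be the linearization at $\varphi$. By Lemma \ref{lem:ell}, $M^{-1}\le\Fcal\le CM^{d-1}$ on $B$. Differentiating the equation twice and using concavity, we get
\[
 \Lcal w_\varphi\ge\Delta h-CM\Fcal\ge-CM^d .
\]
On $\overline B$, consider
\[
 \Psi=w_\varphi+\delta^{-1/2}(\varphi'-\varphi)-M\delta^{-1/4}|z-x|^2 .
\]
We have $\Psi(x)\ge w_\varphi(x)-\delta^{1/2}$, and $\Psi\le\delta^{1/2}$ on $\partial B$. If the maximum is attained on $\partial B$, then $w_\varphi(x)\le2\delta^{1/2}$ and we are done. Otherwise it is attained at an interior point $x'$, where $\Lcal\Psi\le0$. At this point,
\[
 DF(\chi_\varphi)(\chi_{\varphi'}-\chi_\varphi)=\Lcal(\varphi'-\varphi)\le CM^d\delta^{1/4}.
\]
Since $g(\chi_\varphi)=g(\chi_{\varphi'})$, Lemma \ref{lem:trace} gives $w_\varphi(x')\le w_{\varphi'}(x')+CM^2\delta^{1/(4d)}$. Finally, $\Psi(x)\le\Psi(x')$ gives $w_\varphi(x)\le w_\varphi(x')+2\delta^{1/2}$.
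\end{proof}

\begin{prop}\label{prop:regular}
Under the assumptions of Proposition \ref{prop:lower}, $u$ is smooth near $x_0$.
\end{prop}
\begin{proof}
Apply Proposition \ref{prop:lower} with $a=1/(16d)$, and write $w_j=w_{\varphi_{2^{-j}}}$. There is $R>0$ such that $w_j\le2^{aj}$ on $\{|z|<2R\}$ for all large $j$. Consecutive approximations differ by at most $2^{1-j}$. Choose $j_0$ large, with $\sum_{j\ge j_0}2^{(1-j)/8}<R/2$, and put
\[
 R_{j_0}=\tfrac32R,\qquad R_{j+1}=R_j-2^{(1-j)/8}.
\]
Lemma \ref{lem:compare} gives
\[
 \sup_{|z|\le R_{j+1}}w_{j+1}\le\sup_{|z|\le R_j}w_j+C2^{-j/(8d)}\qquad(j\ge j_0).
\]
The errors are summable, so the $w_j$ are uniformly bounded on $\{|z|\le R\}$. By Lemma \ref{lem:reg}(1) and Schauder estimates, the approximations converge smoothly to $u$ near $x_0$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:max}}

\begin{proof}[Proof of Theorem \ref{thm:max}]
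Suppose that $(v-u)|_S$ has a local maximum at $x_0$. After subtracting a small multiple of $|z-x_0|^2$ from $v$, this maximum is strict and $v$ is still strictly admissible. Approximate $v$ on a small closed ball $\overline B$ around $x_0$ by Lemma \ref{lem:smooth}. We obtain a smooth $v'$, with $\chi_{v'}\in\Upsilon$, such that the maximum of $v'-u$ over $S\cap\overline B$ is attained at a point $x_1\in S\cap B$.

Subtract from $v'$ a small multiple of $|z-x_1|^2$ and a constant. Then $v'(x_1)=u(x_1)$, and $v'<u$ on $S\setminus\{x_1\}$ near $x_1$. Now perform the reduction of Section 4.1 at $x_1$, adding the same function $\rho$ to $u$ and $v'$. Proposition \ref{prop:regular} shows that $x_1\notin S$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) Suppose that $u(x)<v(x)$ for some $x\in S$. Fix $\varphi_0\in\mathcal H$. By convexity of $\Upsilon$, the function $v_s=(1-s)v+s\varphi_0$ is strictly admissible for $0<s<1$. For small $s$, the value of $v_s-u$ at $x$ exceeds all its values on $\partial\Omega$. The maximum of $v_s-u$ over the compact set $S\cup\partial\Omega$ is then attained on $S$. This contradicts Theorem \ref{thm:max}.

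(2) If the estimate fails, there are $\Omega_j,u_j,v_j$ satisfying the hypotheses, and points $x_j\in\Omega_j$, such that
\[
 u_j(x_j)\le v_j(x_j)-\tau,\qquad |\nabla^\ell u_j|(x_j)\to\infty .
\]
Extend $u_j,v_j$ to $X$ with the same H\"older seminorms. After passing to a subsequence, $x_j\to x$, and $u_j\to u$, $v_j\to v$ locally uniformly. Let $\Omega_\infty$ be the component of $\{u<v-\tau/2\}$ containing $x$.

Every compact subset of $\Omega_\infty$ lies in a compact connected set $E\subset\Omega_\infty$ that contains a neighbourhood of $x$. For large $j$, the set $E$ contains $x_j$. It also misses $\partial\Omega_j$, because $u_j<v_j$ on $E$. Thus $E\subset\Omega_j$. It follows that $\Omega_\infty\subset\mathcal K$, and that on $\Omega_\infty$ the function $u$ is a H\"older continuous solution and $v$ is admissible. By (1), applied to $v-\tau/2$, the function $u$ is smooth near $x$. Lemma \ref{lem:reg}(2) then bounds $|\nabla^\ell u_j|(x_j)$, a contradiction.
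\end{proof}

\section{The singular set and the Dirichlet problem}

\begin{proof}[Proof of Corollary \ref{cor:sing}]
We have $u\le\widehat u$, since $u$ is admissible. If $u(x)<\widehat u(x)$, then $u(x)<v(x)$ for some competitor $v$, and $x\notin S$ by Theorem \ref{thm:main}. Conversely, suppose that $u$ is smooth near $x$. Then $\chi_u$ lies in the open set $\Upsilon$ near $x$, so adding a small bump function to $u$ gives a competitor. Hence $u(x)<\widehat u(x)$.

If $\rho$ is smooth and strictly plurisubharmonic, then $v=u+\rho$ is strictly admissible. By Theorem \ref{thm:max}, $\rho|_S$ has no local maximum.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dir}]
Let $u$ be the supremum of all nonpositive subsolutions in $\Omega$, and let $\mathrm d$ be the distance to $\partial\Omega$. Fix $R$ with $\overline\Omega\subset\{|z|<R\}$. By Harrington's theorem \cite{Har}, there are $\alpha>0$ and a plurisubharmonic function $\rho$ on $\Omega$ with $C^{-1}\mathrm d^\alpha\le-\rho\le C\mathrm d^\alpha$.

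\textbf{Step 1: boundary decay.} For small $s>0$, choose a continuous function $0\le\eta_s\le1$ that equals $1$ on $\{\mathrm d\le s\}$ and vanishes on $\{\mathrm d\ge2s\}$. Let $\phi_s$ be the continuous plurisubharmonic solution of $\det((\phi_s)_{i\bar j})=\eta_s$ in $\{|z|<R\}$ with zero boundary values \cite{BT}. The $L^2$ estimate in \cite{CP} and the Lipschitz regularity of $\partial\Omega$ give
\[
 \|\phi_s\|_\infty\le C\|\eta_s\|_{L^2}^{1/n}\le Cs^{1/(2n)}.
\]
Consider
\[
 \underline u=\max\{\phi_s+C_1s^{-\alpha}\rho,\ |z|^2-R^2\}.
\]
For a large $C_1$ independent of $s$, the second term is the larger one on $\{\mathrm d>s/2\}$. Hence $\underline u$ is a nonpositive subsolution of $\det=1$. By Maclaurin's inequality, a fixed multiple of $\underline u$ is a competitor for $u$. Taking $s=\sqrt{\mathrm d(z)}$, we obtain
\begin{equation}\label{eq:decay}
 -C\mathrm d^\gamma\le u\le0,\qquad \gamma=\min\{1/(4n),\alpha/2\}.
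\end{equation}
The upper semicontinuous regularization of $u$ is a competitor, so $u$ is a subsolution. It is subharmonic and not identically zero, so $u<0$ in $\Omega$.

\textbf{Step 2: H\"older continuity.} We use Walsh's translation argument \cite{Wa}. For small $a\in\CC^n$, put
\[
 u_a(z)=u(z+a)+C_2|a|(|z|^2-R^2)-C_3|a|^\gamma\quad\text{on }\Omega\cap(\Omega-a).
\]
For large $C_2$ this is a subsolution, because $\sigma_k^{1/k}$ is superadditive on $\Gamma_k$ and $e^{h/k}$ is Lipschitz. Near the boundary of $\Omega\cap(\Omega-a)$ we have $\mathrm d(z)\le2|a|$, so \eqref{eq:decay} gives $u_a<u$ there for large $C_3$. Thus $\max(u,u_a)$, extended by $u$, is a competitor, and $u_a\le u$. Together with \eqref{eq:decay}, this proves $u\in C^\gamma(\overline\Omega)$.

Since $u<0$, the usual argument in Perron's method \cite[Section 4]{CIL} shows that $u$ is a solution. Theorem \ref{thm:main} with $v=0$ gives $u\in C^\infty(\Omega)$.
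\end{proof}

\section{Partial Legendre transform and singular solutions}

\subsection{Construction of the solutions}

For $z_1\in\CC$ and $q\in\RR$, write $r=|z_1|$ and $R=\sqrt{r^2+q^2}$, and put
\[
 G(r,q)=\sup_{t\in\RR}\Big\{qt-\tfrac12\big(r^2e^t+e^{-t}\big)\Big\}.
\]
Away from the half-line $\mathcal I=\{r=0,\ q\ge0\}$, we have
\[
 G=-q\log(R-q)-R,\qquad G_q=-\log(R-q),\qquad G_{qq}=\frac1R,\qquad G_r=-\frac r{R-q}.
\]
Since $G_r=-(R+q)/r$, we get $r^{-1}(rG_r)_r=-1/R$. So $G$ is harmonic on $(\CC\times\RR)\setminus\mathcal I$. Also $G(0,0)=0$, and $G(0,q)=+\infty$ for $q>0$.

Fix $a>0$. For $0<s\le1$, put $\ell(s)=\log(e/s)$ and $m(s)=\ell(s)^{-1-a}$. Then $dm$ is a probability measure on $(0,1]$, and
\begin{equation}\label{eq:mint}
 \int_0^\sigma\frac{m(s)}s\,ds=\frac{m(\sigma)\ell(\sigma)}a .
\end{equation}
In particular, $y_0=-\int\log(2s)\,dm(s)$ is finite. For $0\le\nu\le1$, define
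\[
 \begin{gathered}
 \psi(r,p)=\frac{p^2}2-\frac{r^2}4+\nu G(r,p)+\int_0^1G(r,p-s)\,dm(s),\\
 U(r,y)=\sup_{p\in\RR}\{py-\psi(r,p)\}.
 \end{gathered}
\]
The term $\nu G$ is omitted when $\nu=0$. The function $\psi$ is harmonic off $\mathcal I$, with $\psi_{pp}\ge1$, and $\psi(0,p)=+\infty$ for $p>0$. Write $Y=\psi_p$, and let $p(r,y)$ be the maximizer in the definition of $U$.

For $r>0$, the map $Y(r,\cdot)$ is a diffeomorphism of $\RR$. For $r=0$ and $p<0$,
\begin{equation}\label{eq:axis}
 Y(0,p)=p-\nu\log(2|p|)-\int_0^1\log\big(2(s+|p|)\big)\,dm(s).
\end{equation}
As $p\uparrow0$, this tends to $+\infty$ if $\nu>0$, and to $y_0$ if $\nu=0$. Put
\[
 u_\nu(z_1,z_2)=4U(|z_1|,y_0+\Real z_2)+4\psi(0,0).
\]
By the implicit function theorem, $u_\nu$ is smooth on $\CC^2$ for $\nu>0$, and $u_0$ is smooth outside
\[
 Z=\{z_1=0,\ \Real z_2\ge0\}.
\]
At these smooth points,
\begin{equation}\label{eq:leg}
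 (u_\nu)_{2\bar2}=\frac1{\psi_{pp}},\qquad (u_\nu)_{1\bar2}=-\frac{2\psi_{p1}}{\psi_{pp}},\qquad (u_\nu)_{1\bar1}=-4\psi_{1\bar1}+\frac{4|\psi_{p1}|^2}{\psi_{pp}} .
\end{equation}
Since $4\psi_{1\bar1}+\psi_{pp}=0$, the complex Hessian is positive definite with determinant $1$.

The function $G$ is nonincreasing in $r$, and $|G_r|\le1$ for $q\le0$. Hence
\begin{equation}\label{eq:psir}
 \frac{r^2}4\le\psi(0,p)-\psi(r,p)\le\frac{r^2}4+2r\qquad(p\le0).
\end{equation}
For $\nu=0$, we have $p(0,y)=0$ if $y\ge y_0$. For $y<y_0$ we have $p(0,y)<0$, and $p(0,y)\to0$ as $y\uparrow y_0$. Since $U_y=p$, it follows that
\begin{equation}\label{eq:u0}
 \begin{gathered}
 u_0\ge u_0(0,z_2)+|z_1|^2,\qquad u_0=0\text{ on }Z,\\
 u_0(0,z_2)>0\text{ if }\Real z_2<0,\qquad u_0(0,z_2)=o(|\Real z_2|)\text{ as }\Real z_2\to0 .
 \end{gathered}
\end{equation}

\subsection{Modulus of continuity}

\begin{lem}\label{lem:modulus}
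\begin{enumerate}
\item If $0<\theta<1/(1+a)$, then on every compact set the functions $u_\nu$, $0\le\nu\le1$, have a common modulus of continuity $C\exp(-|\log r|^\theta)$.
\item If $0<\gamma<2a/(2a+1)$, then $u_0$ is of class $C^\gamma$ on compact subsets of $\{\Real z_2\le0\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $T_s=\sqrt{r^2+(p-s)^2}-(p-s)$, so that
\[
 Y=p-\nu\log T_0-\int_0^1\log T_s\,dm(s).
\]
We have $Y\le p$ for $p\le-1$, and $Y\ge p-2\log(r+2)$ for $p\ge0$. So the maximizer $p(r,y)$ is locally bounded, and $U$ is locally bounded and locally Lipschitz in $y$. All these bounds are uniform in $\nu$.

Let $0<r\le p\le1$. Then $T_0\le1$. Moreover, $T_s\le2s$ for $s\ge p/2$, and $T_s\le r^2/p$ for $s\le p/2$. Integrating by parts and using \eqref{eq:mint}, we obtain
\begin{equation}\label{eq:Y}
 Y(r,p)-y_0\ge\int_0^{p/2}\log\frac{2sp}{r^2}\,dm(s)=m(p/2)\Big(2\log\frac pr-\frac{\ell(p/2)}a\Big).
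\end{equation}
In case (1), fix $y_1>y_0$ and choose $c>0$ with $c^{-1-a}\ge y_1-y_0$. For small $r$, define $p_+$ by $\ell(p_+/2)=c|\log r|^{1/(1+a)}$. Then $r\le p_+\le1$, and \eqref{eq:Y} gives $Y(r,p_+)\ge y_1$. In case (2), take $y_1=y_0$ and $p_+=r^\gamma$. Since $2(1-\gamma)>\gamma/a$, \eqref{eq:Y} again gives $Y(r,p_+)\ge y_1$ for small $r$. In both cases,
\[
 p(r,y)\le p_+\le C\varpi(r)\qquad(y\le y_1),
\]
where $\varpi(r)$ denotes $\exp(-|\log r|^\theta)$ or $r^\gamma$, respectively.

If $p=p(r,y)\le0$, then \eqref{eq:psir} gives $U(r,y)\le U(0,y)+3r$. If $p>0$, then convexity of $\psi$ in $p$ and \eqref{eq:psir} give
\[
 U(r,y)\le p\,(y-Y(r,0))-\psi(r,0)\le Cp_++3r+U(0,y).
\]
Thus $0\le U(r,y)-U(0,y)\le C\varpi(r)$ for small $r$ and $y\le y_1$.

It remains to compare two radii $0<r<r'$. If $r'\ge2r$, the last bound gives $U(r',y)-U(r,y)\le C\varpi(r'-r)$. If $r'<2r$, we use that $U$ is nondecreasing and convex in $\log r$, because $u_\nu$ is plurisubharmonic and radial in $z_1$. This gives
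\[
 U(r',y)-U(r,y)\le\frac{\log(r'/r)}{\log2}\big(U(2r',y)-U(r',y)\big)\le C\frac{r'-r}r\varpi(r)\le C\varpi(r'-r),
\]
since $\varpi(r)/r$ is decreasing for small $r$. Away from $r=0$, the same convexity gives a uniform Lipschitz bound.
\end{proof}

For $r>0$, the function $\psi$ depends continuously on $\nu$. By Lemma \ref{lem:modulus}(1), $u_\nu\to u_0$ locally uniformly as $\nu\to0$. So $u_0$ is a continuous plurisubharmonic solution of $\det(u_{i\bar j})=1$ on $\CC^2$. It is not $C^2$ near any point of $Z$, because otherwise $(u_0)_{2\bar2}$, and hence the determinant, would vanish there.

\subsection{Proof of Theorem \ref{thm:ex}}

Write $z_2=y+\sqrt{-1}\,t$, and let $\mathcal Q=\{|z_1|<1,\ |y|<1,\ |t|<2\}$. For $0\le\sigma\le1/2$, put
\[
 u_{\nu,\sigma}=u_\nu+\epsilon\Real(2z_2-z_2^2-\sigma)=u_\nu+\epsilon(2y-y^2+t^2-\sigma).
\]
These functions also solve $\det(u_{i\bar j})=1$. By \eqref{eq:u0}, we can fix $\epsilon>0$ so small that $u_{0,\sigma}>0$ on $\partial\mathcal Q$. Indeed, the added term is positive on the faces $y=1$ and $|t|=2$, and $u_0$ has a positive lower bound on the other faces. Every component of $\mathcal Q\cap\{u_{0,\sigma}<0\}$ is therefore a bounded hyperconvex domain on which $u_{0,\sigma}$ solves \eqref{eq:MA}.

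(1) Choose $a$ with $\theta<1/(1+a)$, and take $\sigma=1/2$. Since $u_{0,\sigma}(0)=-\epsilon/2$, one of these components contains the origin, which belongs to $Z$. Together with Lemma \ref{lem:modulus}(1), this proves the first assertion.

For small $\nu>0$, the smooth function $u_{\nu,\sigma}$ solves \eqref{eq:MA} on $\mathcal Q\cap\{u_{\nu,\sigma}<0\}$. These functions have the required common modulus, and they are at most $-\epsilon/4$ on a fixed ball around the origin. If their Laplacians were uniformly bounded on this ball, Lemma \ref{lem:reg}(1) would imply that $u_0$ is $C^2$ near the origin. This proves the second assertion.

(2) Choose $a$ with $\gamma<2a/(2a+1)$, and take $\nu=\sigma=0$. Write $u=u_{0,0}$. By \eqref{eq:u0}, $\mathcal Q\cap\{u<0\}$ is contained in $\{y<0\}$, and $-u(0,y)\ge\epsilon|y|$ for small $y<0$. Let $\Omega$ be the component containing these points $(0,y)$. Then $u\in C^\infty(\Omega)$, and $u\in C^\gamma(\overline\Omega)$ by Lemma \ref{lem:modulus}(2).

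Parametrize these points by $y=Y(0,p)-y_0$, with $p\uparrow0$. By \eqref{eq:axis} and \eqref{eq:leg},
\[
 \begin{gathered}
 |y|\ge\int_0^1\log\Big(1+\frac{|p|}s\Big)dm(s)\ge m(|p|)\log2,\\
 u_{1\bar1}=\psi_{pp}\ge\int_0^1\frac{dm(s)}{s+|p|}\ge\frac{m(|p|)}{2|p|}.
 \end{gathered}
\]
Hence $(-u)^\beta\Delta u\ge c_\beta\,|p|^{-1}\ell(|p|)^{-(1+a)(1+\beta)}\to\infty$ for every $\beta>0$. \qed

\begin{rem}
Theorem \ref{thm:max} fails for continuous solutions of $\sigma_k(u_{i\bar j})=1$ in $\CC^n$ whenever $2\le k\le n$. Indeed, put $\rho=|z_3|^2+\dots+|z_k|^2$ and
\[
 u=u_0(z_1,z_2)+\rho,\qquad v=|z_1|^2-\Real z_2+(\Real z_2)^2+\rho .
\]
Then $u$ is a solution with singular set $Z\times\CC^{n-2}$, and $v$ is strictly admissible. On the singular set, $v-u=-\Real z_2+(\Real z_2)^2$ has a local maximum at the origin.
\end{rem}

\begin{thebibliography}{99}
\small
\bibitem{BT} E. Bedford and B. A. Taylor, The Dirichlet problem for a complex Monge--Amp\`ere equation, Invent. Math. 37 (1976).
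\bibitem{Be} R. Berman, From Monge--Amp\`ere equations to envelopes and geodesic rays in the zero temperature limit, Math. Z. 291 (2019).
\bibitem{B96} Z. B{\l}ocki, The complex Monge--Amp\`ere operator in hyperconvex domains, Ann. Scuola Norm. Sup. Pisa 23 (1996).
\bibitem{B99} Z. B{\l}ocki, On the regularity of the complex Monge--Amp\`ere operator, Contemp. Math. 222 (1999).
\bibitem{B00} Z. B{\l}ocki, Interior regularity of the complex Monge--Amp\`ere equation in convex domains, Duke Math. J. 105 (2000).
\bibitem{BD} Z. B{\l}ocki and S. Dinew, A local regularity of the complex Monge--Amp\`ere equation, Math. Ann. 351 (2011).
\bibitem{Ca} L. Caffarelli, A localization property of viscosity solutions to the Monge--Amp\`ere equation and their strict convexity, Ann. of Math. 131 (1990).
\bibitem{CKNS} L. Caffarelli, J. J. Kohn, L. Nirenberg and J. Spruck, The Dirichlet problem for nonlinear second-order elliptic equations II, Comm. Pure Appl. Math. 38 (1985).
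\bibitem{CP} U. Cegrell and L. Persson, The Dirichlet problem for the complex Monge--Amp\`ere operator: stability in $L^2$, Michigan Math. J. 39 (1992).
\bibitem{Ch} X. Chen, The space of K\"ahler metrics, J. Differential Geom. 56 (2000).
\bibitem{CW} K.-S. Chou and X.-J. Wang, A variational theory of the Hessian equation, Comm. Pure Appl. Math. 54 (2001).
\bibitem{CIL} M. Crandall, H. Ishii and P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, Bull. Amer. Math. Soc. 27 (1992).
\bibitem{DK14} S. Dinew and S. Ko{\l}odziej, A priori estimates for complex Hessian equations, Anal. PDE 7 (2014).
\bibitem{DK17} S. Dinew and S. Ko{\l}odziej, Liouville and Calabi--Yau type theorems for complex Hessian equations, Amer. J. Math. 139 (2017).
\bibitem{EGZ} P. Eyssidieux, V. Guedj and A. Zeriahi, Viscosity solutions to degenerate complex Monge--Amp\`ere equations, Comm. Pure Appl. Math. 64 (2011).
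\bibitem{FM} H. Fang and B. Ma, preprints on G{\aa}rding and ideal G{\aa}rding polynomials (2026), as cited in \cite{GJWX} and \cite{FLZZ2}.
\bibitem{FLZZ1} J. Fu, X. Li, D. Zhang and Z. Zhang, Nakai--Moishezon type criteria for Hessian type equations on compact K\"ahler manifolds, arXiv:2609.40238.
\bibitem{FLZZ2} J. Fu, X. Li, D. Zhang and Z. Zhang, On semistable Hessian type equations, arXiv:2611.41861.
\bibitem{GJWX} K. Ghosh, X. Jin, Z. Wang and Y. Xu, Geodesics for generalised complex Hessian equations, arXiv:2611.25768.
\bibitem{GH} G. Gibbons and S. Hawking, Gravitational multi-instantons, Phys. Lett. B 78 (1978).
\bibitem{Gu} B. Guan, The Dirichlet problem for complex Monge--Amp\`ere equations and regularity of the pluri-complex Green function, Comm. Anal. Geom. 6 (1998).
\bibitem{GM} R. Guyett and R. Mc Gowan, Regularity of solutions to complex Monge--Amp\`ere equations in big classes, arXiv:2611.23094.
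\bibitem{Har} P. Harrington, The order of plurisubharmonicity on pseudoconvex domains with Lipschitz boundaries, Math. Res. Lett. 15 (2008).
\bibitem{Hat} K. Hattori, The nonuniqueness of the tangent cones at infinity of Ricci-flat manifolds, Geom. Topol. 21 (2017).
\bibitem{He} W. He, On the regularity of the complex Monge--Amp\`ere equations, Proc. Amer. Math. Soc. 140 (2012).
\bibitem{HMW} Z. Hou, X.-N. Ma and D. Wu, A second order estimate for complex Hessian equations on a compact K\"ahler manifold, Math. Res. Lett. 17 (2010).
\bibitem{LLZ} C. Li, J. Li and X. Zhang, A $C^{2,\alpha}$ estimate of the complex Monge--Amp\`ere equation, J. Funct. Anal. 275 (2018).
\bibitem{Lin} C.-M. Lin, On the convexity of general inverse $\sigma_k$ equations, J. Funct. Anal. 285 (2023).
\bibitem{Lu} C. H. Lu, Viscosity solutions to complex Hessian equations, J. Funct. Anal. 264 (2013).
\bibitem{LN} C. H. Lu and V.-D. Nguyen, Degenerate complex Hessian equations on compact K\"ahler manifolds, Indiana Univ. Math. J. 64 (2015).
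\bibitem{Po} A. V. Pogorelov, The Minkowski multidimensional problem, Winston, 1978.
\bibitem{Sa} O. Savin, Small perturbation solutions for elliptic equations, Comm. Partial Differential Equations 32 (2007).
\bibitem{Sc} F. Schulz, A $C^2$-estimate for solutions of complex Monge--Amp\`ere equations, J. Reine Angew. Math. 348 (1984).
\bibitem{SY} R. Shankar and Y. Yuan, Hessian estimates for the sigma-2 equation in dimension four, Ann. of Math. 201 (2025).
\bibitem{Sz} G. Sz\'ekelyhidi, Fully non-linear elliptic equations on compact Hermitian manifolds, J. Differential Geom. 109 (2018).
\bibitem{TWWY} V. Tosatti, Y. Wang, B. Weinkove and X. Yang, $C^{2,\alpha}$ estimates for nonlinear elliptic equations in complex and almost complex geometry, Calc. Var. Partial Differential Equations 54 (2015).
\bibitem{Wa} J. B. Walsh, Continuity of envelopes of plurisubharmonic functions, J. Math. Mech. 18 (1968).
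\bibitem{ZZ} J. Zhang and X. Zhang, The interpolation method for the complex Hessian equation on compact K\"ahler manifolds, arXiv:2610.07852.
\end{thebibliography}

\end{document}
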